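\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Heegaard genus is linear in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Heegaard genus of a compact orientable $3$-manifold with empty or toroidal boundary is at most a universal constant times the rank of its fundamental group. In particular, the tunnel number of a knot is bounded linearly by the rank of its group.
\end{abstract}

\maketitle

\section{Introduction}

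Let $M$ be a compact connected orientable $3$-manifold. Its \emph{rank} is the least number of elements that generate $\pi_1(M)$. Its \emph{Heegaard genus} $g(M)$ is the least genus of a handlebody from which $M$ can be built by attaching $2$- and $3$-handles. Such a handlebody carries the fundamental group, so $\rank(M)\le g(M)$. If $M$ is the exterior of a knot $\mathfrak k$, then $g(M)-1$ is the tunnel number $t(\mathfrak k)$. Allowing only meridians as generators gives the parallel inequality $w(\mathfrak k)\le b(\mathfrak k)$ between meridional rank and bridge number.

In both cases one wants to know whether a small generating set forces a simple decomposition. For meridians this is the problem of Cappell and Shaneson \cite[Problem 1.11]{Kirby}; see \cite{BDJW,Dutra,GGLW} for satellite knots. For arbitrary generators Waldhausen asked whether $\rank(M)=g(M)$. This fails for Seifert manifolds \cite{BZ}, and the difference can be arbitrarily large for graph manifolds \cite{SW} and for hyperbolic manifolds \cite{Li}. The question that remains is whether the ratio is bounded \cite{AN,Li}. Even the existence of some bound for the genus in terms of the rank is recorded as open in \cite{BS,Zev}.

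The closest results are the following. Biringer and Souto \cite{BS} bound the genus of a hyperbolic manifold in terms of its rank and its injectivity radius. Zevenbergen \cite{Zev} shows that rank equals genus for all but finitely many closed arithmetic manifolds of each rank. Weidmann \cite{W2} reduces the general question to the hyperbolic case.

Here we show that the ratio is bounded. We do not compute the constant.

\begin{theorem}\label{thm1}
There is a constant $C$ such that $g(M)\le C\rank(M)$ for every closed orientable hyperbolic $3$-manifold $M$.
\end{theorem}

\begin{theorem}\label{thm2}
There is a constant $C$ such that $g(M)\le C\rank(M)$ for every compact connected orientable $3$-manifold $M$ with empty or toroidal boundary.
\end{theorem}

Thus $t(\mathfrak k)+1\le C\rank\pi_1(S^3\setminus\mathfrak k)$ for every knot, and $g(M)\le Cg(M')$ whenever $\pi_1(M')$ surjects onto $\pi_1(M)$. Moreover, the rank gradient of a tower of finite covers vanishes exactly when its Heegaard gradient does.

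We prove Theorem \ref{thm1} by building $M$ from submanifolds with incompressible boundary. A folding argument (Section \ref{sec:fold}) finds a minimal set of $\kappa$ generators that satisfy a relation. Section \ref{sec:carrier} absorbs them, using a number of handles proportional to $\kappa$ plus the change in Euler characteristic. These costs telescope. The main new step is Section \ref{sec:fill}. There the smallest submanifold carrying a relation is given totally geodesic boundary, and a convex core is grown in it until just before a relation appears. The two boundaries then have almost the same area, which forces the core to fill almost everything.

The folding argument is a variant of Weidmann's Nielsen method \cite{W1}. It is organized by a complexity, as in \cite{Dutra}, although no result of that paper is used. The curvature estimate for convex hulls is Kleiner's \cite{Kleiner}. Giving the guts of a manifold totally geodesic boundary in order to obtain a sharp inequality goes back to \cite{AST}.

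\section{Basic definitions}

All $3$-manifolds are orientable. The letter $C$ and the notation $O(\cdot)$ refer to universal constants, which may change from line to line.

\subsection{Handles and reductions}
Let $N$ be a compact $3$-manifold and $S$ a union of components of $\partial N$. Write $h(N,S)$ for the least number of $1$-handles in a handle decomposition of $N$ based on $S\times I$. Put $h(N)=h(N,\emptyset)$ and $\chi(N,S)=\chi(N)-\chi(S)$. If $N$ is connected, then $g(N)=h(N)$. For a closed surface $F$, let $x(F)$ be the sum of $\max\{0,-\chi\}$ over its components.

\begin{lemma}\label{lem:haken}
The number $h(N,S)$ does not increase if we attach a $2$- or $3$-handle to $\partial N\setminus S$, delete a component disjoint from $S$, or cut along a disk with boundary in $\partial N\setminus S$.
\end{lemma}

\begin{proof}
Only the last case needs an argument. By the strong Haken theorem \cite{Sch}, a Heegaard surface can be isotoped to meet the given disk in at most one circle. Cutting then gives Heegaard splittings of the pieces, with no more $1$-handles in total.
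\end{proof}

Let $N$ be irreducible, and let $N'\subset N$ be a compact submanifold whose frontier $F$ is a closed surface. If a component of $F$ is compressible, we compress along a disk that meets $F$ only in its boundary. If a component is a sphere, we give the ball it bounds to the side that surrounds it. After finitely many such moves $F$ is incompressible and contains no sphere. We call the result a \emph{reduction} of $N'$ in $N$. Reduction does not increase $x(\partial N')$, and it changes both sides of $F$ by the operations of Lemma \ref{lem:haken}. The image in $\pi_1(N)$ of the group of a new component is conjugate into that of an old one.

\subsection{Convex cores}\label{sub:cores}
A finitely generated subgroup of a convex cocompact Kleinian group of infinite covolume is convex cocompact (Thurston; see \cite{Morgan}). So is a finitely generated free subgroup of a cocompact lattice, by tameness and the covering theorem \cite{Agol,CG,Canary}. If $G\ne1$ is torsion-free and convex cocompact, the boundary area of the $t$-neighborhood of its convex core tends to $-4\pi\chi(G)$ as $t\to0$ \cite{Thurston}.

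\subsection{Polyhedra}\label{sub:poly}
A \emph{polyhedron} is a compact connected hyperbolic $3$-manifold $P$ whose boundary, possibly empty, consists of totally geodesic \emph{faces}. The faces meet at an angle $\pi/n$, with $n$ large and odd, along disjoint short simple closed geodesics, the \emph{corners}. Thus $P$ is the convex core of a complete manifold $\widehat P$, and $\area(\partial P)=-4\pi\chi(P)$.

An acylindrical pared manifold whose parabolic locus consists of annuli, and which is not a solid torus or a pared $I$-bundle, is a polyhedron with the cores of these annuli as corners. To see this, apply hyperbolization and orbifold Dehn filling to its double \cite{Morgan,Thurston}.

We use the thick--thin decomposition of the orbifold obtained by doubling $P$, in the following standard form \cite[Chapter 5]{Thurston}, \cite{KR}. The thin part of $P$ consists of disjoint \emph{tubes}, which are metric neighborhoods of radius at least $1$ of the following objects:
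\begin{enumerate}
\item a closed geodesic in the interior;
\item a corner, or a closed geodesic in a face;
\item a geodesic arc orthogonal to faces at both ends.
\end{enumerate}
A tube of the second kind is a solid torus meeting $\partial P$ in a longitudinal annulus. A tube of the third kind is a copy of $D^2\times I$, called a \emph{slab}. Its \emph{middle disk} lies in the plane bisecting the arc.

Let $P_0$ be the closure of the complement of the tubes. There are universal constants $0<\delta<\rho_0$ with the following properties. A ball of radius $100\rho_0$ centered in $P_0$ is embedded and misses the corners. It meets the union of $\partial P$ and the middle disks in a subset of one plane. The manifold $P_0$ has a uniformly bilipschitz triangulation of mesh at most $\rho_0$, in which $P_0\cap\partial P$ and the frontiers of the tubes are full subcomplexes. A simplex disjoint from a component of $\partial P$ has distance at least $\delta$ from it. The thick part of a convex cocompact manifold has such a triangulation too.

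\section{Filling a polyhedron}\label{sec:fill}

Fix a polyhedron $P$ and a union $S$ of components of $\partial P$. Put $\partial_+P=\partial P\setminus S$. On $P$, let $f$ be the minimum of $1$ and the distance to the union of $\partial P$ and the middle disks. Put $f=0$ on $\widehat P\setminus P$.

Let $\rho=\delta/100$. Let $\varepsilon>0$ be sufficiently small in terms of $P$, and let $P_\varepsilon$ be the $\varepsilon$-neighborhood of $P$. We write $\per$ for perimeter. The mean curvature $H$ is the sum of the principal curvatures and is positive for balls.

\begin{definition}
A \emph{barrier} is a compact smooth $3$-submanifold $Y\subset\widehat P$, together with a smooth strictly convex neighborhood $P'$ of $P$, such that $Y\subset P'\subset P_\varepsilon$ and:
\begin{enumerate}
\item[(B1)] $Y$ contains all points of $P'$ whose nearest point in $P$ is close enough to $S$ or to a corner;
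\item[(B2)] $H\ge-f$ on $\partial Y$, and $H>0$ outside $P$;
\item[(B3)] if $y\in P'\setminus Y$ lies within $\rho_0$ of $P_0$, then its component in $B(y,\rho)\setminus Y$ leaves $P'$ or has volume at least $c_0$.
\end{enumerate}
The universal constant $c_0>0$ comes from Lemma \ref{lem:barrier}. The barrier is \emph{total} if
\[
\per(Y\cap P)\ge\area(\partial P)+\int_{P\setminus Y}f .
\]
\end{definition}

\begin{definition}
A finite family of non-cyclic groups $G_v$ has \emph{type $k$} if:
\begin{enumerate}
\item $G_v$ is a free product of $\kappa_v$ groups, each infinite cyclic or the group of a component of $S$;
\item every component of $S$ occurs exactly once in the whole family;
\item $\sum_v(\kappa_v-1)\le k$.
\end{enumerate}
Let $X_\circ\to P$ be the disjoint union of the convex cores of a family of subgroups of $\pi_1(P)$ of type $k$. Add finitely many closed geodesics. Then attach, along their boundaries, finitely many geodesic arcs, and annuli that are each mapped onto a closed geodesic. The result $X\to P$ is a \emph{frame of type $k$} if the groups of its components again form a family of type $k$.
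\end{definition}

The goal of this section is the following statement.

\begin{proposition}\label{prop:fill}
Let $X$ be a frame of type $k$, and let $\beta$ be a loop in $X$ that is null-homotopic in $P$. Suppose that, for every barrier $Y$ whose interior contains the image of $X$, one of the following holds:
\begin{enumerate}
\item $Y$ is total;
\item each component of $X$ is $\pi_1$-injective in $Y$, and $\beta$ is essential in $Y$.
\end{enumerate}
Then $a:=k+\chi(P,S)$ is non-negative, and $h(P,S)\le C(a+k+1)$.
\end{proposition}

\subsection{Barriers and cores}

\begin{lemma}\label{lem:barrier}
Let $K\subset P$ be a compact set containing $S$ and the corners, and let $L$ be a compact neighborhood of $K$ in $\widehat P$. There is a barrier $Y$, with $K$ in its interior, such that every bounded $E\supset L$ satisfies
\[
\per(E)+\int_Ef\ \ge\ \per(Y\cap P)+\int_Yf-\varepsilon .
\]
\end{lemma}

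\begin{proof}
Choose a smooth $\tilde f$ with $0\le\tilde f\le f$ and $\int(f-\tilde f)\le\varepsilon/2$. Choose a smooth $\varphi\ge0$, supported in a fixed compact convex set and positive on $P_\varepsilon$, with $\int_{\widehat P\setminus L}\varphi\le\varepsilon/2$. We take $\varphi$ very large on a fixed neighborhood of $K$. Intersecting with a convex set does not increase perimeter. Hence
\[
J(E)=\per(E)+\int_E\tilde f+\int_{\widehat P\setminus E}\varphi
\]
has a compact minimizer $E_0$. By the standard regularity theory \cite{Maggi}, $\partial E_0$ is smooth, with $H=\varphi-\tilde f$.

Let $\Omega$ be the component of a point $y\notin E_0$ in $B\setminus E_0$, where $B$ is a small embedded ball about $y$. Put $m(t)=\vol(\Omega\cap B(y,t))$. Comparing $E_0$ with $E_0\cup(\Omega\cap B(y,t))$ gives $\area(\partial\Omega\cap B(y,t))\le m'+m$. The isoperimetric inequality gives $m^{2/3}\le C(2m'+m)$, and therefore $m(t)\ge t^3/C$.

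This provides $c_0$. It also shows that $K$ lies in the interior of $E_0$ once $\varphi$ is large enough near $K$, because $J(E_0)$ is bounded independently of $\varphi$.

Choose $P'$ very close to $P$ and transverse to $\partial E_0$. Let $Y$ be $E_0\cap P'$ with its edges rounded. These edges are convex and lie outside $P$, where both surfaces have $H>0$, so the rounding can be done with $H>0$. Then $Y$ is a barrier and $Y\cap P=E_0\cap P$. The inequality follows from $J(E)\ge J(E_0)$ and $\per(E_0)\ge\per(E_0\cap P)$.
\end{proof}

Let $X$ be a compact connected complex. A map $X\to Y$ is \emph{taut} if each point of the image of $\widetilde X\to\widetilde Y$ is an interior point of a geodesic segment contained in that image. The components of a frame are taut.

\begin{lemma}\label{lem:core}
Let $Y$ be a component of a barrier, with $\partial Y\neq\emptyset$. Let $X\to\operatorname{int}Y$ be taut, and let $G\le\pi_1(Y)$ be the image of $\pi_1(X)$. In the cover of $Y$ belonging to $G$, the lift of $X$ lies in the interior of a compact $C^{1,1}$ submanifold $W$ with
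\[
\int_{\partial W}(1-f^2/4)\le-4\pi\chi(G)+\varepsilon',
\]
where $\varepsilon'>0$ is as small as we like.
\end{lemma}

\begin{proof}
We first change the metric. Let $s<0$ be the signed distance to $\partial Y$. On a thin collar that misses the image of $X$ we have $|\Hess s|\le\lambda$ and $\Delta s\ge-\psi$, where $\psi$ is arbitrarily close to $f$.

The function $q(s)=\lambda/(e^{-\lambda s}-1)$ satisfies $q'=q^2+\lambda q$. Let $u(s)$ vanish off the collar, with $u'$ equal to $q$ times a non-decreasing cutoff that is $1$ near $\partial Y$. Then $u''\ge u'^2+\lambda u'$. Multiply the metric by $e^{2u}$. If the unit normal $\nu$ of a plane makes an angle $\vartheta$ with $\nabla s$, its new curvature $K'$ satisfies
\begin{align*}
e^{2u}K'&=-1-u'\bigl(\Delta s-\Hess s(\nu,\nu)\bigr)-u''\sin^2\vartheta-u'^2\cos^2\vartheta\\
&\le-1+u'\psi-u'^2\ \le\ -1+\psi^2/4 .
\end{align*}
The new metric is conformally compact. So it is complete, its curvature lies between $-b^2$ and a negative constant for some $b$, and the levels of $s$ near $0$ are convex. In particular $Y$ is aspherical and atoroidal. By hyperbolization and \S\ref{sub:cores}, $G$ is quasiconvex.

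Let $\mathcal C$ be the closed convex hull, in the new metric, of the image of $\widetilde X$. It lies in a bounded neighborhood of that image \cite[Proposition 2.5.4]{Bow}. Let $W_t$ be the quotient by $G$ of its $t$-neighborhood. This is a compact $C^{1,1}$ manifold \cite{Walter} with $\chi(\partial W_t)=2\chi(G)$. Let $0\le k_1\le k_2$ be the principal curvatures of $\partial W_t$, defined almost everywhere.

We claim that $k_1\le b^2t$. Suppose $k_1>b^2t+\eta$ at a point $z$, with $\eta>0$, and let $y\in\mathcal C$ be nearest to $z$. Take a small surface through $y$, normal to $[y,z]$, with both principal curvatures at $y$ equal to $\eta$. Let $d$ be the signed distance to it. By the Riccati equation, the level $\{d=t\}$ has principal curvatures at most $\eta+b^2t$ at $z$. So $d|_{W_t}$ has a strict local maximum at $z$. Moving along $\nabla d$, we see that $d|_{\mathcal C}$ has a strict local maximum at $y$.

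The function $e^d$ is strictly convex near $y$. Removing from $\mathcal C$ a small cap $\{d>-\eta'\}$ about $y$ therefore leaves a closed convex set. By tautness this set still contains the image of $\widetilde X$. This contradiction proves the claim.

The Gauss--Bonnet theorem in the new metric now gives
\[
\int_{\partial W_t}(1-\psi^2/4)\,dA\le\int_{\partial W_t}-K'\,dA'\le-4\pi\chi(G)+b^2t\int_{\partial W_t}(k_1+k_2)\,dA' .
\]
The last integral is the derivative of the area of $\partial W_t$, so it is integrable over $0<t<1$. Hence the last term tends to $0$ along some sequence $t\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fill}}

\emph{Step 1: the last barrier that is not total.}
Lift $\beta$ to a closed path in $\mathbb H^3$. Let $e_s$ be the projection of the geodesic from $\beta(0)$ to $\beta(s)$. Let $X_s$ be $X$ together with the disk swept out by the $e_t$ with $t\le s$, attached along $\beta|_{[0,s]}$. It is taut and deformation retracts to $X$. The loop $\beta$ is null-homotopic in the image of $X_1$.

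Let $R_s\subset P_\varepsilon$ be a thin neighborhood of $e_s$, of the corners, and of the arcs and closed geodesics used to build $X$. We choose one radius for all $s$, so small that $R_s$ has volume and boundary area at most $\varepsilon$. Choose $0=s_0<\dots<s_p=1$ with $e_s\subset\operatorname{int}R_{s_i}$ for $s_i\le s\le s_{i+1}$.

Let $Y_0=P'$, and let $W_0$ be a thin neighborhood of $X_\circ$ in the corresponding covers. Given $W_i$, let $L_i$ be the union of its image and $R_{s_i}$. This is a neighborhood of the image of $X_{s_{i+1}}$, of $S$ and of the corners. Lemma \ref{lem:barrier} gives a barrier $Y_{i+1}$. If it is not total, then the components of $X$ are $\pi_1$-injective in it, and we apply Lemma \ref{lem:core} to the components of $X_{s_{i+1}}$ to obtain $W_{i+1}$.

Since $\beta$ dies at the end, some $Y_{i+1}$ is total. For the first such $i$ write $Y,W,L$ for $Y_i,W_i,L_i$. Then $W$ lies in the cover $\widehat Y$ of $Y$ belonging to a family $\{G_v\}$ of type $k$, and it contains the distinguished lift $\widehat S$ of $S$. Let $\mu$ be the area measure of $\partial W$ pushed forward to $P'$, with total mass $|\mu|$. We have
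\begin{gather}
\int(1-f^2/4)\,d\mu\le4\pi(k-\chi(S))+\varepsilon=\area(\partial P)+4\pi a+\varepsilon,\label{eq:upper}\\
\per(E)\ge\area(\partial P)+\int_{P\setminus E}f-\varepsilon\qquad\text{for all bounded }E\supset L.\label{eq:lower}
\end{gather}
The boundary of $L$ lies in the union of $\partial R_{s_i}$ and the image of $\partial W$. So $\per(L)\le|\mu|+\varepsilon$.

\smallskip
\emph{Step 2: the excess area is small.}
Put $\xi=|\mu|+2\varepsilon-\area(\partial P)$. Taking $E=L$ in \eqref{eq:lower} gives $\int_{P\setminus L}f\le\xi$. Taking $E=L\cup\{f>t\}$ gives, for almost every $t$,
\[
\mu\{f>t\}\le\xi+\area(\{f=t\}\setminus L).
\]
Integrate against $2t\,dt$ over $[0,1]$. The coarea formula yields
\[
\int f^2d\mu\le\xi+2\int_{P\setminus L}f\le3\xi .
\]
Now \eqref{eq:upper} gives $\xi/4\le4\pi a+3\varepsilon$. As $\xi\ge0$ and $a$ is an integer, we obtain
\[
a\ge0,\qquad\xi\le16\pi a+1 .
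\]

\smallskip
\emph{Step 3: most of $P$ lifts to $\widehat Y$.}
Fix a small universal $\eta>0$. Consider balls $B$ of radius $\rho$ or $4\rho$ centered within $\rho_0$ of $P_0$. Call $B$ \emph{good} if
\[
\vol\bigl((P\cap2B)\setminus L\bigr)\le\eta^4\quad\text{and}\quad\mu(B)\le\area(B\cap\partial P)+\eta .
\]

We claim that a family of balls that are not good and have disjoint doubles has $O(\xi)$ members. The set $P\cap2B\cap\{f\le t\}$ has volume $O(t)$. So each ball that violates the first condition contributes a definite amount to $\int_{P\setminus L}f$.

Suppose $B$ violates only the second condition. Increase its radius by at most $\eta^2$ to get a ball $B'$ with $\area((\partial B'\cap P)\setminus L)\le\eta^2$. Adding $B'\cap P_\varepsilon$ to $L$ lowers the bound $|\mu|+\varepsilon$ for the perimeter by at least $\eta-O(\eta^2)-O(\varepsilon)\ge\eta/2$. By \eqref{eq:lower} there are at most $2\xi/\eta$ such balls. This proves the claim.

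Call $z\in P_0$ \emph{good} if all our balls centered within $\delta$ of $z$ are good. Call a simplex \emph{bad} if it contains a point that is not good. There are $O(\xi)$ bad simplices. Since $\vol(L\setminus Y)\le\varepsilon$, property (B3) gives:

\begin{enumerate}
\item[(G)] If $z$ is good and $y\in P'\setminus Y$ lies within $\delta$ of $z$, then $y$ is joined to $\partial P'$ in $B(y,\rho)\setminus Y$. By (B1), $y$ lies within $2\rho$ of $\partial_+P$.
\end{enumerate}

Let $U_0$ be the union of the simplices that are not bad and miss $\partial_+P$. Then $P'\cap B(z,\delta/2)\subset Y$ for $z\in U_0$. We show that \emph{some finite cover of $U_0\cup S$ lifts to $\widehat Y$, with $\widehat S$ as its only sheet over $S$.}

Push each $z\in U_0$ along the normal to $S$, if necessary, to a point $z'$ at distance at least $2\rho$ from $S$. The ball $B(z',\rho)$ lies in $Y$ and has $\mu$-measure at most $\eta$. By the relative isoperimetric inequality, $W$ fills almost all or almost none of each of its lifts to $\widehat Y$. Call a lift of the first kind \emph{full}.

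The other lifts meet $W$ in total volume $O(\eta^{3/2})$, while the image of $W$ nearly fills the ball. So there is a full lift. There are only finitely many, since $W$ is compact, and fullness is locally constant in $z$. The full lifts therefore form a finite cover of $U_0$.

Now let $z\in U_0\cap S$, and consider the lifts of $B(z,4\rho)\cap P'$. In the lift that meets $\widehat S$, the part of $\partial W$ behind $\widehat S$ has area at least $\area(B(z,4\rho)\cap S)-O(\varepsilon)$. Suppose that another lift were full. In it, the normals to $S$ through points of $W\cap B(z',\rho)$ leave $W$ before they leave $P'$. This gives additional area at least $\rho^2/C$, although $B(z,4\rho)$ is good. So the only full lift is the one at $\widehat S$, as claimed.

\smallskip
\emph{Step 4: the rest of $P$ has few handles.}
Call a tube \emph{good} if it meets no bad simplex. A good tube that misses $\partial_+P$ has its boundary in $Y$, and so it lies in $Y$. Otherwise, at a point of the closure of the complement of $Y$ in the tube that is farthest from its core, we would have $H\le-2$.

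Call a good slab with both ends on $\partial_+P$ \emph{closed} if its middle disk lies in $Y$, and \emph{open} otherwise. Let $m$ be the number of open slabs.

Let $\mathcal V$ be the full subcomplex spanned by the vertices that lie in $\partial_+P$, or that lie in a bad simplex but not in $S$. The remaining vertices span a subcomplex $\mathcal U\subset U_0\cup S$. Let $U\subset Y$ be a thin regular neighborhood of the union of:
\begin{enumerate}
\item $\mathcal U$, $S$, and the collar of $P'$ behind $S$;
\item the good tubes that miss $\partial_+P$;
\item the middle disks of the closed slabs, pushed into $\operatorname{int}Y$.
\end{enumerate}
Items (2) and (3) add no new loops. So the group of each component of $U$ has a finite index subgroup whose image in $\pi_1(Y)$ is conjugate into some $G_v$.

Let $V$ be the closure of $P'\setminus U$, and put $\partial_+=V\cap\partial P'$. In $P_0$ the manifold $V$ is a regular neighborhood of $\mathcal V$. In an open slab it is a collar of $\partial_+$ with one $1$-handle. In every other good tube it is a collar of $\partial_+$ or empty. Any remaining tube contributes a ball or a solid torus. This is attached along a surface whose number of boundary curves is at most a constant times the number of bad simplices that the tube meets. Hence $V$ is built from $\partial_+\times I$ with the $m$ one-handles of the open slabs and at most $b=O(\xi)$ other handles.

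We now bound $m$. Take a point outside $Y$ on the middle disk of an open slab. Extend the slab to $P'$, and let $d$ be the distance to its middle plane. On either side of the disk, consider the component of the complement of $Y$ adjacent to our point. An interior maximum of $d$ on its closure would give $H\le-2\tanh d<-f$. So this component reaches $\partial P'$ or the side of the slab. In the second case it continues to $\partial P'$ by (G). We obtain an arc in $P'\setminus Y$, with ends on $\partial_+$, that runs once over the $1$-handle.

We use rational homology. The image of $H_2(Y,U)$ in $H_2(P',U)\cong H^1(V,\partial_+)$ vanishes on these $m$ arcs, so it has dimension at most $b$. Thus the kernel of $H_1(U,S)\to H_1(Y,S)$ has dimension at most $b$. By Step 3, its image lies in the image of $H_1(\widehat Y,\widehat S)$, which has dimension at most $2k$. If $m>0$, then $H_3(U,S)=0$, and so
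\[
2k+b\ge-\chi(U,S)=-\chi(P,S)-\chi(V,\partial_+)\ge-\chi(P,S)+m-b .
\]
Hence $m\le a+k+2b$, and $h(V,\partial_+)\le C(a+k+1)$.

\smallskip
\emph{Step 5: conclusion.}
If $P$ is an $I$-bundle with $\partial P=S$, then $h(P,S)\le1$. Assume that it is not. The barrier $Y$ is aspherical, hence irreducible. Let $U'$ be a reduction of $U$ in $Y$.

The group of each component of $U'$ is one-ended, injects into $\pi_1(Y)$, and is virtually conjugate into some $G_v$. By Kurosh's theorem it is commensurable with the group of a component of $S$. So each component of the frontier of $U'$ is parallel in $Y$ to a component of $S$ \cite{Wald}. After adding the product regions, $U'$ is a collar of $S$.

By Lemma \ref{lem:haken}, $h(P,\partial_+P)\le h(V,\partial_+)$. Cancel superfluous $0$- and $3$-handles and turn the decomposition upside down. This gives
\[
h(P,S)\le h(P,\partial_+P)-\chi(P,S)+1\le C(a+k+1).\qed
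\]

\section{Carrying a relation}\label{sec:carrier}

Let $Q$ be a compact connected irreducible $3$-manifold with incompressible, possibly empty, boundary. Assume that $\pi_1(Q)$ is infinite and contains no $\mathbb Z^2$, and that $Q$ is not an $I$-bundle.

\begin{definition}
A \emph{marked group} is a free product $G=H_1*\dots*H_n*F$, with $F$ free of finite rank, together with a homomorphism $\theta:G\to\pi_1(Q)$ that is injective on each $H_i$. Each $\theta(H_i)$ is either conjugate to the group of a boundary component, or infinite cyclic with a non-trivial peripheral element. No boundary component occurs twice in the first way. The \emph{length} of $G$ is $\kappa=n+\rank F$.

A \emph{defect} is an element of $G\setminus\{1\}$, not conjugate into any $H_i$, whose image is trivial or peripheral. Free splittings and free factors of $G$ are always taken relative to the $H_i$. We call $G$ \emph{minimal} if it has a defect but no proper free factor has one.
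\end{definition}

Fix a minimal marked group of length $\kappa\ge2$. Its image is non-trivial.

\begin{definition}
A \emph{carrier} is a compact connected submanifold $N\subset Q$, meeting $\partial Q$ in a union $\partial_-N$ of components, such that $\theta$ lifts to a homomorphism $\psi:G\to\pi_1(N)$ that makes $G$ a marked group with a defect. Here only $\partial_-N$ counts as peripheral. We put $\partial_+N=\partial N\setminus\partial_-N$. A carrier is \emph{hyperbolic} if it is aspherical and its group contains no $\mathbb Z^2$.
\end{definition}

\begin{proposition}\label{prop:carrier}
There is a hyperbolic carrier $N$ with $\chi(N,\partial_-N)\ge-\kappa$ and
\[
h(N,\partial_-N)\le C\bigl(2\kappa+\chi(N,\partial_-N)\bigr).
\]
\end{proposition}

\subsection{A smallest carrier}

\begin{lemma}\label{lem:cut}
If a carrier is cut along a disk with boundary in $\partial_+N$, then one of the pieces is a carrier. Hence any reduction of a carrier inside a hyperbolic carrier has a component that is a hyperbolic carrier.
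\end{lemma}

\begin{proof}
The group $G$ acts on the tree dual to the disk, and the $H_i$ and the defect are elliptic. Suppose that there is no fixed point. Map the tree of a free splitting of $G$ to this tree, and fold edges from distinct orbits as long as possible. We obtain a non-trivial free splitting.

If two edges of one orbit can still be folded, then a vertex group meets $\ker\psi$ non-trivially. Otherwise the map of trees is injective, and the defect lies in a vertex group. Both contradict minimality. So $\psi(G)$ fixes a vertex. Every boundary group meeting $\psi(G)$ non-trivially fixes the same vertex.
\end{proof}

A hyperbolic carrier $N$ with incompressible boundary is \emph{tight} if the complement in $N$ of each carrier with incompressible frontier is a collar of $\partial_+N$. By Lemma \ref{lem:cut} and Kneser--Haken finiteness, every hyperbolic carrier contains a tight one. In particular $Q$ does.

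\begin{lemma}\label{lem:bounded}
The numbers $x(\partial N)$, for tight carriers $N$, are bounded.
\end{lemma}

\begin{proof}
We may assume $\partial N\ne\emptyset$. Give the interior of $N$ a convex cocompact metric. Let $K$ be the union of the ends facing $\partial_-N$ and the images of the convex cores of $\psi(G)$ and of the groups of $\partial_-N$. The area of $\partial K$ is at most a number $A$ that depends only on $G$ and $\partial Q$. The closed geodesic of a peripheral element of $\psi(G)$ lies in both relevant cores. So a submanifold into which $K$ can be homotoped, fixing the far part of these ends, contains a carrier.

Triangulate the thick part. Call a tetrahedron bad if its star meets $\partial K$ in more than a small universal area. There are $O(A)$ bad tetrahedra. Every other tetrahedron is almost contained in $K$ or almost disjoint from $K$, and the two kinds do not meet. Let $L$ be the union of the tubes, the bad tetrahedra, and the tetrahedra of the first kind. Its frontier consists of $O(A)$ triangles and of subsurfaces of tori with $O(A)$ boundary edges.

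In each tetrahedron of the second kind, project $K$ radially to the boundary, from a point outside $K$ for which the image has small area. Then project the remaining faces to their edges. This homotopes $K$ into the union of $L$ and a graph. Cut the edges of this graph, using Lemma \ref{lem:cut}. We obtain a carrier $N'$ with $x(\partial N')=O(A)$. Its reduction has a component isotopic to $N$, so $x(\partial N)=O(A)$.
\end{proof}

From now on $N$ is a tight carrier with $x(\partial N)$ maximal.

\begin{lemma}\label{lem:min}
If $N'\subset N$ is a hyperbolic carrier, then $N\setminus N'$ lies in a collar of $\partial_+N$.
\end{lemma}

\begin{proof}
We may assume that $N'$ is tight. A component of its reduction in $N$ is isotopic to $N$. All components of $\partial N'$ have genus at least two, so any compression would give $x(\partial N)<x(\partial N')$. Thus $N'$ already has incompressible frontier.
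\end{proof}

\subsection{Proof of Proposition \ref{prop:carrier}}

\emph{Step 1: decomposing $N$.}
We may assume that $N$ is not a collar of a component of $\partial Q$. The characteristic submanifold \cite{JS,Joh} of $N$ then meets each component of $\partial_-N$ in a proper subsurface. Choose on each such component a simple closed curve that meets every essential curve of that subsurface essentially.

Take the characteristic decomposition of $N$ pared along these curves. It cuts $N$ along essential annuli with boundary in $\partial_+N$. The pieces are solid tori, $I$-bundles of negative Euler characteristic that miss $\partial_-N$, and polyhedra. The corners of the polyhedra are the chosen curves and the cores of the annuli.

Insert solid tori so that each annulus has a solid torus on exactly one side. Let $T$ be the dual tree. At a vertex that is not a solid torus, the stabilizers of distinct edges intersect trivially.

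\smallskip
\emph{Step 2: splitting $G$.}
The $H_i$ are elliptic on $T$. Starting from the given free product, fold to the graph of groups of $\psi(G)$. Since the edge groups are cyclic, this takes finitely many folds \cite{KMW}. If $\psi$ is injective, let $\mathcal B$ be the final splitting.

Otherwise consider the first fold that changes the fundamental group. It identifies two edges at a vertex, or enlarges the group of one edge, and produces an edge group $E$. Take the edges being folded, with their groups and terminal vertex groups, and put $E$ at their common origin. The new terminal vertex group is a proper quotient of the fundamental group of this small graph of groups. Use that fundamental group itself as the vertex group, and call the vertex \emph{special}. This gives a splitting $\mathcal B$ of $G$. If $T$ is a point and $\psi$ is not injective, then $G$ itself is special. Its small graph of groups is any decomposition into two proper free factors, which inject by minimality.

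Make $\mathcal B$ minimal by deleting redundant leaves. Some defect lies in a vertex group, so all edge groups of $\mathcal B$ are infinite cyclic. Each vertex group $G_v$ is a free product of $\kappa_v$ groups, each infinite cyclic or conjugate to a surface group $H_i$. Additivity of the Euler characteristic gives
\begin{equation}\label{eq:add}
\sum_v(\kappa_v-1)=\kappa-1 .
\end{equation}

\smallskip
\emph{Step 3: there are $O(\kappa)$ annuli.}
By \eqref{eq:add}, at most $2\kappa$ vertex groups are non-cyclic. Collapse each connected subgraph of cyclic vertices. Its group is still cyclic, because $G$ is torsion-free and hyperbolic. The resulting graph has first Betti number at most $\kappa$.

It has at most $\kappa$ cyclic leaves. Indeed, killing all other vertex groups maps $G$ onto a free product with one non-trivial factor for each such leaf. This map kills the surface groups, so Grushko's theorem applies. It follows that $O(\kappa)$ edges meet a non-cyclic vertex.

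Each collapsed subgraph can be mapped into a single solid torus. So $\psi$ is induced by a map that crosses only $O(\kappa)$ of the annuli. The homotopies of the defect and of powers of the cyclic $H_i$ into $\partial_-N$ cross at most two annuli each. Cutting along any other annulus would leave a hyperbolic carrier, contrary to Lemma \ref{lem:min}.

\smallskip
\emph{Step 4: the $I$-bundles.}
For a piece $P$, let $k_P$ be the sum of $\kappa_v-1$ over the vertices above $P$. Suppose that $P$ is an $I$-bundle, and give its base a hyperbolic metric with geodesic boundary. The convex cores of the groups $\psi(G_v)$ above $P$ have total area at most $2\pi k_P$. If their images missed an interior point, drilling the fiber over that point would leave a hyperbolic carrier, contrary to Lemma \ref{lem:min}. Hence $-\chi(P)\le k_P$ and $h(P)\le k_P+2$.

\smallskip
\emph{Step 5: the polyhedra.}
Let $P$ be a polyhedron and put $S=P\cap\partial_-N$. We build a frame $X$ of type $k_P$ from the following components:
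\begin{enumerate}
\item the convex core of each non-cyclic, non-special $G_v$ above $P$;
\item the convex core of the group of each component of $S$ that is not among the $H_i$;
\item if the special vertex lies above $P$, the convex cores of the non-trivial vertex groups of its small graph of groups, joined by annuli and arcs according to the edges.
\end{enumerate}
If (3) occurs, let $\beta$ represent a non-trivial element of the special group that lies in $\ker\psi$. Otherwise let $\beta$ be constant.

Let $Y$ be a barrier whose interior contains the image of $X$. Identify the piece $P$ with $P'$, and let $N_Y\subset N$ be obtained by replacing $P'$ with $Y$. This makes sense by (B1). The interior of $Y$ has a negatively curved metric in which the corners are distinct simple closed geodesics. So $N_Y$ is aspherical and splits acylindrically, and its group contains no $\mathbb Z^2$.

The edge groups of $\mathcal B$ are carried in $X$ by closed geodesics that map to corners. So $\psi$ lifts to a homomorphism $\psi_Y:G\to\pi_1(N_Y)$. The $H_i$ remain peripheral, up to finite index, since $Y$ contains the cores of the groups of $S$. If $\psi$ is injective, then its defect remains peripheral for the same reason. If there is a special vertex above another piece, then $\psi_Y$ is not injective.

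Consequently, if alternative (2) of Proposition \ref{prop:fill} fails, a component of $N_Y$ is a hyperbolic carrier. By Lemma \ref{lem:min}, $P'\setminus Y$ then lies in a collar of $\partial_+N$. We show that $Y$ is total.

Let $\Omega$ be a component of $P\setminus Y$. A lift $\widetilde\Omega\subset\widetilde P$ lies in the collar of one plane $\Pi\subset\partial\widetilde N$. Since the annuli are essential, at most one face of $\widetilde P$ belongs to $\Pi$. By (B2), the distance to $P$ has no positive local maximum on the closure of the complement of $Y$. So a point of $\Omega\cap\partial P$ is joined to $\partial P'$, outside $Y$ and over the same face. Thus $\widetilde\Omega$ meets no face other than the one belonging to $\Pi$.

If there is such a face, let $d$ be the distance to its plane. Otherwise let $d$ be the distance to the corner that separates $\widetilde P$ from $\Pi$. In both cases $d$ descends to $\Omega$, and $\Delta d\ge2\tanh d\ge f$. The divergence theorem gives
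\[
\area(\partial\Omega\cap\operatorname{int}P)\ge\area(\Omega\cap\partial P)+\int_\Omega f .
\]
Summing over $\Omega$ shows that $Y$ is total.

Proposition \ref{prop:fill} therefore applies. It gives $a_P:=k_P+\chi(P,S)\ge0$ and $h(P,S)\le C(a_P+k_P+1)$.

\smallskip
\emph{Step 6: conclusion.}
By \eqref{eq:add} and Step 4, we have $0\le\sum a_P\le\kappa-1+\chi(N,\partial_-N)$, where the sum is over the polyhedra. There are $O(\kappa)$ pieces and annuli, and gluing along an annulus costs one $1$-handle. Adding the estimates proves the proposition.\qed

\section{Heegaard genus of hyperbolic manifolds}\label{sec:fold}

We now prove Theorem \ref{thm1}. Let $M$ be closed and hyperbolic, and put $\Gamma=\pi_1(M)$. A compact submanifold $Z\subset M$ is \emph{essential} if $\partial Z$ is incompressible in $M$ and contains no sphere. We allow $Z=\emptyset$ and $Z=M$.

Let $T$ be the tree dual to $\partial Z$. A vertex is \emph{black} if it belongs to $Z$, and \emph{white} otherwise. A \emph{link} is a pair of black vertices whose stabilizers intersect non-trivially.

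\begin{definition}
A \emph{system} for $Z$ consists of a $\Gamma$-invariant set of links with finitely many orbits, and a connected $\Gamma$-graph $\Lambda$ with finite quotient whose edges are permuted freely. The links generate an equivalence relation on the black vertices. The vertices of $\Lambda$ are of three kinds:
\begin{enumerate}
\item the \emph{classes} of this relation, each occurring exactly once;
\item \emph{cyclic} vertices, whose stabilizer is infinite cyclic and has a non-trivial element that fixes a black vertex;
\item \emph{free} vertices, with trivial stabilizer.
\end{enumerate}
Let $\ell$, $n$ and $n'$ be the numbers of orbits of links, classes and cyclic vertices. The \emph{weight} of the system is $3b_1(\Lambda/\Gamma)+3n+2n'$. Its \emph{complexity} $c$ is $\ell$ plus four times the weight. We put $\Phi=2c-\chi(Z)\ge0$.
\end{definition}

Identifying two orbits of classes does not change the weight, and neither does enlarging the stabilizer of a class. Suppose that $Z\subset Z'$ are essential and that each component of $Z'$ contains a component of $Z$. Then a system for $Z$ descends to a system for $Z'$ of no larger complexity.

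\begin{lemma}\label{lem:step}
Let $Z\ne M$ be essential and equipped with a system. Then there is an essential $Z'$ with a system such that $\Phi'<\Phi$ and $h(Z')-h(Z)\le C(\Phi-\Phi')$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $Z=\emptyset$, a Cayley graph is a system with $\Phi=24\rank(M)$. Repeated use of Lemma \ref{lem:step} ends with $Z=M$, and gives $h(M)\le24C\rank(M)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
We may assume that $c$ is minimal for $Z$. To \emph{add} a submanifold of the complement to $Z$ means to take the union, reduce it in the complement of $Z$, and discard the components that contain no component of $Z$.

\smallskip
\noindent\textbf{Case 1: two black vertices have non-cyclic common stabilizer.}
The characteristic submanifold of the complement contains an $I$-bundle of negative Euler characteristic. Adding it costs one $1$-handle and increases $\chi$.

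\smallskip
Assume from now on that Case 1 does not hold. Then no component of the complement is an $I$-bundle, and each link determines a maximal cyclic subgroup $A\le\Gamma$. The links of the system that determine a given $A$ generate an equivalence relation. We call its classes with more than one member \emph{blocks}. The stabilizer $A_B$ of a block $B$ lies in $A$.

\smallskip
\noindent\textbf{Case 2: a block $B$ has two members $z,z'$ adjacent to one white vertex $u$.}
The resulting annulus is enclosed by a solid torus of the characteristic submanifold of the complement. Add this solid torus to $Z$, attached only along the one or two annuli belonging to $z$ and $z'$. This costs at most three $1$-handles, does not decrease $\chi$, and identifies $z$ with $z'$. We show that it saves an orbit of links.

Let $B$ have $\nu$ orbits under $A_B$. Since $A_B$ is cyclic, the least number of orbits of links that connect $B$ is $\nu-1$ if $A_B$ is generated by stabilizers of members, and $\nu$ otherwise. If $z$ and $z'$ lie in distinct orbits, then $\nu$ drops and we are done.

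Suppose that $z'=\gamma z$ with $\gamma\in A_B$. Disjoint properly embedded incompressible annuli in the open solid torus $\mathbb H^3/A$ carry the same subgroup. So all edges fixed by non-trivial elements of $A$ have the same stabilizer $A_0$ in $A$. At most one vertex has a larger stabilizer in $A$, and that vertex is fixed by $A$. As $\gamma\notin A_0$ fixes $u$, this vertex is $u$. Hence $B$ needed $\nu$ orbits of links. The solid torus has group $A$, so $A$ fixes the image of $z$, and $\nu-1$ orbits now suffice.

\smallskip
\noindent\textbf{Case 3: neither case holds.}
We first describe the stabilizer $H$ of a class. Consider the incidence graph of its members and blocks, and a reduced path in it through members $z_0,\dots,z_j$. Each segment $[z_{i-1},z_i]$ of $T$ has length at least $4$. Consecutive segments overlap in at most one edge, since Case 1 fails. So $d(z_0,z_j)\ge2j$.

Thus the incidence graph is a tree. For each vertex $u$ of $T$, the group $H_u=H\cap\Gamma_u$ has bounded orbits in this tree, and so fixes a member or a block. If $H_u\ne1$, it therefore has a non-trivial element that fixes a member. If $u$ is white, then $H_u$ is cyclic or is the stabilizer of an edge from $u$ to a member.

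For the stabilizer $H$ of a class or of a cyclic vertex, let $T_H$ be the union of the fixed sets of the non-trivial elements of $H$. It is a subtree of $T$. A \emph{model} of a system is obtained by replacing each such vertex of $\Lambda$ by a copy of $T_H$, and mapping the result equivariantly to $T$. The copies of $T_H$ map by inclusion. After subdivision, each of the remaining edges, called \emph{free}, maps to an edge or to a vertex. In the second case it is \emph{degenerate}. Among models of systems with the same links and the same complexity, choose one with the fewest orbits of non-degenerate free edges.

A \emph{cluster} is a component of the graph formed by all vertices and the degenerate edges. It lies over a vertex $u$ of $T$. Its quotient graph of groups has fundamental group $G=H_1*\dots*H_j*F$, where the $H_i$ are groups of the form $H_u$. There is a natural map $\theta:G\to\Gamma_u$. If $u$ is white, then $G$ is a marked group. No boundary component occurs twice, because each black vertex lies in exactly one class.

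We can rechoose the degenerate edges of a cluster, adding a free vertex if needed, so that a given free factor of $G$ is carried by a subcluster. This does not change the complexity. We use it for two moves.

\smallskip
\emph{Move 1.} Suppose that $\langle t\rangle$ is a free factor containing no conjugate of an $H_i$, and that a positive power of $\theta(t)$ is trivial or fixes a black vertex. Collapse the loop of $t$ to a free or a cyclic vertex. This lowers the weight, so it cannot occur.

\smallskip
\emph{Move 2.} Let $G'$ be a free factor of length $\kappa\ge2$. Let $Z'\supset Z$ be essential, and suppose that $\theta(G')$ fixes a black vertex $z$ for $Z'$. Suppose also that each component of $Z'$, except perhaps that of $z$, contains a component of $Z$. We claim that $Z'$ has a system of complexity at most $c-\kappa$.

We collapse the subcluster of $G'$ equivariantly to the class of $z$. To make this consistent, we add one orbit of links for each orbit of non-free vertices $y$ of the subcluster.

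If $y$ belongs to a class, then a non-trivial element fixes both $z$ and a member of the class, and we link these two. Suppose that a cyclic vertex with group $\langle\gamma\rangle$ contains $i$ orbits of such vertices $y$. The corresponding translates $z_1,\dots,z_i$ of $z$ are all fixed by a power of $\gamma$. We link $z_1$ to $\gamma z_1,z_2,\dots,z_i$.

At most $\kappa$ orbits of links are added. In $\Lambda/\Gamma$, a connected subgraph of weight at least $2\kappa$ becomes a single class, of weight $3$. So the complexity drops by at least $4(2\kappa-3)-\kappa\ge\kappa$, as claimed.

\smallskip
If $u$ is black, then Move 2 applies with $Z'=Z$ whenever $G$ has length at least two. By Move 1 and the minimality of $c$, the group of a black cluster is therefore trivial or a single $H_i$.

Suppose that the group of a white cluster has a defect. Choose a minimal free factor $G'$ with a defect. By Move 1 it has length $\kappa\ge2$. Let $N$ be given by Proposition \ref{prop:carrier}. Add $N$ to $Z$, keeping also the component provided by Lemma \ref{lem:cut}. Then $\chi(Z')-\chi(Z)\ge\chi(N,\partial_-N)$. Move 2 gives
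\[
\Phi-\Phi'\ge2\kappa+\chi(N,\partial_-N)>0,\qquad h(Z')-h(Z)\le h(N,\partial_-N)\le C(\Phi-\Phi'),
\]
as required.

It remains to show that some white cluster has a defect. Suppose that none has. Then $\theta$ is injective for every cluster, so every cluster is a tree. Suppose that two non-degenerate edges $e,e'$ at one cluster have the same image in $T$.

They cannot both lie in subtrees $T_H$. If they did, they would start at distinct non-free vertices of the cluster, and a product of non-trivial elements of their stabilizers would be a defect. So we may assume that $e$ is free.

Suppose that $e'=\gamma e$. Then $\gamma$ stabilizes the cluster and fixes an edge of $T$, so it fixes a non-free vertex of the cluster. In this case we replace $e'$ by the edge of the corresponding $T_H$ with the same image. So we may assume that $e$ and $e'$ lie in distinct orbits.

Now replace $e$, equivariantly, by a degenerate edge joining the terminal vertices of $e$ and $e'$. The graph stays connected and the complexity is unchanged. This contradicts the choice of the model.

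Hence the model with its clusters collapsed immerses in $T$, and the model is a tree. As $\Gamma$ is freely indecomposable and not cyclic, it is the stabilizer of a class. So the stabilizer of each white vertex is cyclic or an edge stabilizer. A component of the complement of $Z$ is then a product \cite{Wald}, which we have excluded.
\end{proof}

\section{Knot exteriors and toroidal manifolds}

We finish with the proof of Theorem \ref{thm2}. The reduction to the hyperbolic case follows Weidmann \cite{W2}. Put $r=\rank(M)$.

Suppose first that $M$ is hyperbolic with cusps. By \cite{FP}, for any $g_0$ there is a closed hyperbolic Dehn filling in which every Heegaard surface of genus at most $g_0$ is isotopic to a Heegaard surface of $M$, possibly with boundary tori on both sides. Filling does not increase the rank. So Theorem \ref{thm1} gives such a surface of genus at most $Cr$. A compression body of genus $g_0$ has $h\le2g_0$, and hence $h(M)\le2Cr$.

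For a Seifert manifold, both the rank and $h$ differ by a bounded amount from the number of generators in the standard presentation of the base orbifold group; see \cite{BZ}. For a Sol manifold $h$ is bounded. The only manifold of rank zero is $S^3$.

Under connected sum the rank is additive and $h$ is subadditive. By geometrization, we may therefore assume that $M$ is irreducible, is not a Sol manifold, and has a JSJ decomposition into hyperbolic and Seifert pieces $M_v$ along $e>0$ tori. This splitting is $k$-acylindrical for a universal $k$ \cite{WZ}.

Consider a minimal reduced $k$-acylindrical splitting, with non-trivial edge groups, of a group of rank $r$. Its number of edges is at most $C(k)r$ by \cite{W1}. By \cite{W2}, the sum of the ranks of its vertex groups exceeds the sum of the ranks of its edge groups by at most $C(k)r$. Thus $e$ and $\sum_v\rank(M_v)$ are both $O(r)$. Gluing along a torus costs one $1$-handle, so
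\[
g(M)\le\sum_vh(M_v)+e\le Cr.\qed
\]

\end{document}
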